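# Smooth harmonic extensions of degree-zero maps and full regularity for the relaxed Dirichlet energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth map $g:\partial B^3\to S^2$ of degree zero has a smooth harmonic extension. The infimum of the Dirichlet energy among smooth extensions is attained, and every minimizer of the Bethuel–Brezis–Coron relaxed energy is smooth up to the boundary.

## 1. Introduction

Cheeger and Naber [CN] estimated the regularity scale of minimizing harmonic maps and minimal currents, and Naber and Valtorta [NV1] made the estimates sharp. For maps, these results depend on the fact that minimizers do not concentrate energy in codimension two. When such concentration is allowed, regularity can fail badly: stationary maps into general smooth targets can have singular sets of dimension $n-2$ [JLY].

Concentration in codimension two is also the obstacle in the following classical problem, usually attributed to Schoen (see [HL1, BBC, Br, R]).

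> Does every smooth $g:\partial B^3\to S^2$ of degree zero have a smooth harmonic extension? Is the infimum of the energy among smooth extensions attained?

The best previous results known to me are the following.

* Hardt and Lin [HL1] showed that the infimum over smooth maps can exceed the infimum over $H^1$. Thus the theory of $H^1$ minimizers does not answer the question.
* Bethuel, Brezis and Coron [BBC] identified the relaxed energy $\mathcal F(v)=\int|\nabla v|^2+8\pi L(v)$, where $L(v)$ is the length of a minimal connection of the singularities. Its minimizers are exactly the weak limits of smooth minimizing sequences. Their regularity was left open.
* Giaquinta, Modica and Souček [GMS] proved that these minimizers are smooth outside a closed set of locally finite length. See also Lin [L].
* Bethuel and Brezis [BB] obtained isolated singularities when $8\pi$ is replaced by a smaller constant.
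* In the axially symmetric class, singularities of degree zero do occur [HLP]. For higher rotational weights see [M, DWW].

**Theorem 1.** *Let $\Omega\subset\mathbb R^3$ be a smooth, bounded, uniformly convex domain, and let $g\in C^\infty(\partial\Omega;S^2)$ have degree zero. Every sequence minimizing $\int_\Omega|\nabla v|^2$ among smooth extensions of $g$ has a subsequence converging strongly in $H^1$ to a harmonic map $u\in C^\infty(\overline\Omega;S^2)$.*

*In particular, $g$ has a smooth harmonic extension, the infimum among smooth extensions is attained, and every minimizer of $\mathcal F$ with boundary value $g$ is smooth on $\overline\Omega$.*

The proof starts by lifting a smooth map to $\mathbb C^2$ and perturbing the lift linearly. The origin has codimension four, so almost every perturbation gives a smooth competitor. Averaging their energies gives an exact inequality (§3), which forces all tangent cones to be lines (§4). The same inequality yields a Harnack inequality for the logarithm of a regularity scale along a tube of concentrated energy (§§5–6). Consequently a singular segment cannot end inside $\Omega$ (§7). Convexity keeps the singular set away from $\partial\Omega$ (§8).

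The averaging is inspired by the projection argument of Hardt and Lin [HL2] and by Marchal's exclusion of collisions [Mc]. Lemma 3 is a twisted Hörmander estimate [Hö], used in the spirit of Berndtsson [Be]. The use of a regularity scale, necks and an approximating curve follows ideas of [CN, NV2].

## 2. Limits of minimizing sequences

For a smooth map $v$ into $S^2$, put
$$e=\tfrac14|\nabla v|^2,\qquad Q_{ij}=\tfrac12 v_i\cdot v_j,\qquad T=eI-Q,$$
$$\mathsf B=\tfrac12\,(v\cdot v_2\times v_3,\ v\cdot v_3\times v_1,\ v\cdot v_1\times v_2).$$
Then $\operatorname{div}\mathsf B=0$. The *excess* in a unit direction $N$ is $\varepsilon=e-N\cdot\mathsf B$. For $N=e_3$ we have $4\varepsilon=|v_2-v\times v_1|^2+|v_3|^2$. It follows that
$$|\mathsf B|\le e,\qquad |\mathsf B-eN|^2\le2e\varepsilon,\qquad |\mathsf B-TN|\lesssim\varepsilon. \tag{2.1}$$

Fix a minimizing sequence $u_k$. After passing to a subsequence, $u_k\rightharpoonup u$, and $e,Q,T,\mathsf B$ converge to measures $\mu,Q,T,\mathsf B$ on $\overline\Omega$. By convexity, (2.1) persists for the densities with respect to $\mu$. Comparison using position-dependent rotations shows that $u$ is weakly harmonic. Comparison using diffeomorphisms shows that $\operatorname{div}T=0$ in $\Omega$.

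We use the following result of [GMS, BBC]. There is an integer rectifiable $1$-current $L$ in $\overline\Omega$ with
$$\mathsf B=\mathsf B(u)\,dx+2\pi L,\qquad \mu\ge e(u)\,dx+2\pi\|L\|,$$
and $\int e(u)+2\pi\mathbf M(L)$ is at least the infimum of $\int e$ over smooth extensions. For a minimizing sequence this gives
$$\mu=e(u)\,dx+2\pi\|L\|. \tag{2.2}$$

Put $\theta(x,r)=\mu(B_r(x))/4\pi r$. The monotonicity formula is
$$4\pi\big(\theta(x,R)-\theta(x,r)\big)=\int_{B_R(x)\setminus B_r(x)}\frac{Q(y-x,y-x)}{|y-x|^3}. \tag{2.3}$$
Let $\Theta(x)=\theta(x,0+)$ and $\Sigma=\{x\in\Omega:\Theta(x)>0\}$.

There is $\varepsilon_0\in(0,\frac14)$ such that $\theta(x,r)\le\varepsilon_0$ implies that $L=0$, $u$ is smooth, and $r^2|\nabla u|^2\lesssim\theta(x,r)$ on $B_{r/4}(x)$. Indeed, $\|L\|$ has density at least one almost everywhere, and weakly harmonic maps with small Morrey norm are smooth [E, RS]. In the interior we must therefore show that $\Sigma=\emptyset$.

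Suppose $u$ has small oscillation on a circle $\mathcal O$ disjoint from $\Sigma$. Degree theory for $u_k$, with strong convergence near $\mathcal O$, shows that the flux of $\mathsf B$ through a spanning disc belongs to
$$2\pi\mathbb Z+\mathcal A(\mathcal O),\qquad |\mathcal A(\mathcal O)|\lesssim\Big(\int_{\mathcal O}|\nabla u|\Big)^2. \tag{2.4}$$
Here $2\mathcal A$ is the signed spherical area enclosed by $u(\mathcal O)$.

A *blow-up* is a limit of rescalings of $(\mu,Q,\mathsf B)$ at points $x_i\to x_0\in\Omega$ and radii $r_i\to0$. Its density is either zero or at least $\varepsilon_0$ at each point. Where the density is zero, the rescaled maps converge smoothly along a subsequence. Blow-ups of blow-ups are blow-ups.

## 3. The averaging inequality

We begin with two linear estimates. For a measure $\nu\ge0$ in $\mathbb R^3$, write
$$P_h\nu(x)=\int_{B_h(x)}\frac{d\nu(y)}{|x-y|},\qquad I_h\nu(x)=\int_{B_h(x)}\frac{d\nu(y)}{|x-y|^2}.$$

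**Lemma 2.** *For $\xi\ge0$,*
$$\int(1+P_{4h}\nu)^{-3/2}\,I_h(\xi\nu)^2\,dx\lesssim\int\min(1,P_{4h}\nu)\,\xi^2\,d\nu .$$

*Proof.* Since $I_h(\xi\nu)^2\le I_h\nu\cdot I_h(\xi^2\nu)$, it suffices to bound
$$\int_{B_h(y)}(1+P_{4h}\nu)^{-3/2}\,I_h\nu\,|x-y|^{-2}\,dx .$$
Put $r_i=2^{1-i}h$, $\theta_i=\nu(B_{r_i}(y))/r_i$ and $A_i=\sum_{l\le i}\theta_l$. On the shell $r_{i+1}<|x-y|\le r_i$ we have $P_{4h}\nu\gtrsim A_i$. The integral of $I_h\nu\,|x-y|^{-2}$ over this shell is $\lesssim\sum_{l\le i}2^{l-i}\theta_l$. The total is therefore
$$\lesssim\sum_l\theta_l(1+A_l)^{-3/2}\lesssim\min(1,P_{4h}\nu(y)).\qquad\square$$

In the plane, let $\mathcal Cb(z)=\frac1{2\pi}\int\frac{b(y)}{z-y}\,dy$, so that $2\partial_{\bar z}\mathcal Cb=b$. The *potential* of a function means its convolution with $-\frac1{2\pi}\log|z|$.

**Lemma 3.** *Let $F>0$ be $C^2$ and log-concave, with $G=F'>0$ and $G'>0$. Let $\omega,\xi\ge0$ and $b$ be smooth and compactly supported, with $|b|^2\le\omega\xi$. Suppose $-\Delta W=\omega$ and $|z|^{-2}\lesssim G'(W)\lesssim|z|^{-1}$ at infinity. Then*
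$$\int G'(W)|\mathcal Cb|^2\le\int G(W)\,\xi .$$

*Proof.* Evaluate $F,G,G'$ at $W$. For compactly supported complex $X$, two integrations by parts give
$$\int\frac{|\partial_z(GX)|^2}{G'}-\frac14\int G\omega|X|^2=\int F|X_{\bar z}|^2+\Big(\frac{G^2}{G'}-F\Big)|X_z|^2\ge0 .$$
Hence, for every test function $n=GX$,
$$\Big|\int\overline{\mathcal Cb}\;2n_z\Big|^2=\Big|\int\bar b\,n\Big|^2\le\int G\xi\cdot\int\frac{|2n_z|^2}{G'} .$$
The functions $n_z$ are dense in $L^2(1/G')$, because $L^2(G')$ contains no nonzero entire function. The claim follows by duality. $\square$

Define
$$F_0(v)=v_++\tfrac14e^{-2|v|},\qquad G_0=F_0',\qquad G_0'(v)=e^{-2|v|}.$$

Let $(\mu,\mathsf B)$ be the limit of §2 or a blow-up, and let $O$ be a bounded, simply connected open subset of its domain. Call $(U,j)$ *admissible* on $O$ if
$$U=\int k(x,y)\,d\mu(y)+c(x),\qquad j=\int\mathbf k(x,y)\,d\mathsf B(y),$$
with the following properties.

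* The function $c$ is $C^1$, and the kernels have compact support in $y$.
* The kernels $k,\nabla_xk,\mathbf k$ are continuous off the diagonal.
* We have $C^{-1}|x-y|^{-1}-C\le k\le C|x-y|^{-1}$ and $|\nabla_xk|+|\mathbf k|\le C|x-y|^{-2}$.
* The kernel $\mathbf k$ inverts curl in $O$ for every divergence-free field.

**Proposition 4.** *Let $(U,j)$ be admissible, and let $n\ge1$ satisfy $e^{3U/2n}\in L^1_{\rm loc}$. Let $0\le\eta\in C^1_c(O)$ and $0<\delta\in C^1(O)$, and put*
$$\alpha=(a\eta-\delta)_+,\qquad V=U+n\log\alpha .$$
*If $N$ is a $C^1$ vector field with $|N|\le1$, then for almost every $a>0$,*
$$2\int G_0(V)\,d(\mu-N\cdot\mathsf B)\le\int G_0'(V)\big(|\nabla V|^2+|j|^2\big)-2\int j\cdot\operatorname{curl}\big(G_0(V)N\big). \tag{3.1}$$
*The integrals are over $\{\alpha>0\}$. One may add the gradient of any $H^1$ function to $j$.*

*Proof.* **Smooth maps.** Lift a smooth map $v$ through the Hopf fibration to $\psi:\overline\Omega\to S^3\subset\mathbb C^2$. Put $\mathbf a=\operatorname{Im}\langle\nabla\psi,\psi\rangle$. With the appropriate orientation, $\operatorname{curl}\mathbf a=\mathsf B(v)$.

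For $\chi\in C_c^\infty(O;\mathbb C)$ and $\zeta\in S^3$, let
$$v_\zeta=[\psi+\chi\zeta]\in\mathbb{CP}^1=S^2 .$$
Suppose $1$ is a regular value of $|\chi|$. Then $\psi+\chi\zeta$ can vanish only if $\zeta$ lies in the image of the surface $\{|\chi|=1\}$ under $-\psi/\chi$. So $v_\zeta$ is a smooth competitor for almost every $\zeta$.

The density $e([\Psi])$ is the Levi form of $\log|\Psi|^2$, evaluated on $\partial_i\Psi$ and summed over $i$. The spherical mean of the logarithm in $\mathbb R^4$ is
$$\operatorname*{mean}_{\zeta\in S^3}\ \log|\Psi+p\zeta|^2=\log|\Psi|^2+2F_0\Big(\log\frac{|p|}{|\Psi|}\Big).$$
For $|p|<|\Psi|$ this holds because $\Delta\log|x|^2=4|x|^{-2}$ is harmonic. The other case follows by symmetry.

Take the Levi form in $(\Psi,p)$, and write $\chi=e^{V+i\phi}$ and $j=\mathbf a-\nabla\phi$. We obtain
$$\operatorname*{mean}_\zeta\ e(v_\zeta)=e(v)-G_0(V)e(v)+\tfrac12G_0'(V)\big(|\nabla V|^2+|j|^2\big).$$
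Every $j$ with $\operatorname{curl}j=\mathsf B(v)$ arises in this way. By Sard's theorem and approximation, (3.1) with $N=0$ holds for $u_k$ whenever $e^V$ is Lipschitz with compact support. The error tends to zero with $k$, independently of $V$ and $j$. Integration by parts gives general $N$.

**Passage to the limit.** Define $U_k,j_k$ from $u_k$ using the same kernels. Temporarily replace $n\log\alpha$ by $n\log\alpha-\sigma/\alpha$, where $0<\sigma\le1$. Integrate in $a$ over a compact interval.

The right side becomes a quadratic polynomial in $(\nabla U_k,j_k)$. By the substitution $a\mapsto n\log\alpha-\sigma/\alpha$, its quadratic, linear and constant coefficients are bounded respectively by
$$C(1+U_{k,+})^{-2},\qquad C,\qquad C_\sigma(1+U_{k,+})^2 .$$
We have $U_k\to U$ in $L^2$ and $(\nabla U_k,j_k)\to(\nabla U,j)$ in $L^1$. So the right side converges provided that, with $\mu_k=e(u_k)dx$,
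$$\lim_{h\to0}\ \limsup_k\int(1+U_{k,+})^{-2}(I_h\mu_k)^2=0 .$$

Fix a large $K$. Since $\Theta\ge\varepsilon_0$ on $\Sigma$, we have $U_k\ge K$ on a neighborhood of $\Sigma\cap\operatorname{spt}\eta$ for large $k$. By Lemma 2, this neighborhood contributes $O(K^{-1/2})$. Away from $\Sigma$, (2.2) shows that $\mu_k$ converges in $L^1$ to a smooth density, and Lemma 2 gives $O(h^2)$. This proves convergence.

The left side is lower semicontinuous, as one sees by truncating the kernel $k$. The same argument passes the inequality from rescalings to a blow-up.

Finally let $\sigma\to0$. The first two coefficient bounds are uniform in $\sigma$, and the third coefficient is at most $C(1+U_+)e^{U/n}$. Dominated convergence applies. The interval of $a$'s was arbitrary, so (3.1) follows. A fixed smooth gradient may be added to $j$ throughout, and the $H^1$ case follows by approximation. $\square$

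## 4. Cones are lines

An *$m$-line* is a pair $\mu=2\pi m\,\mathcal H^1\llcorner\ell$, $\mathsf B=\mu\,e_\ell$, where $\ell$ is a line with unit direction $e_\ell$ and $m\in\mathbb N$.

**Proposition 5.** *A blow-up with $\theta(0,r)\equiv m>0$ is an $m$-line. In particular, $\Theta$ is integer valued.*

*Proof.* By (2.3), $Qx=0$. Thus $\mathsf B$ is radial, and the conservation laws give
$$\mu=dr\otimes\mu_S,\qquad \mathsf B=\tfrac{x}{|x|}\,dr\otimes b_S,\qquad \mu_S(S^2)=4\pi m,\qquad b_S(S^2)=0 .$$
Away from finitely many points $p_i$, these measures come from a harmonic map, which extends smoothly to $S^2$ [SU]. At $p_i$ they have atoms $2\pi m_i>0$ and $2\pi b_i$. By (2.1) and (2.4), $|b_i|\le m_i$ and $b_i\in\mathbb Z$. There is at least one atom, since a nonconstant harmonic map $S^2\to S^2$ has nonzero degree.

On $S^2$, solve $-\Delta U_S=\mu_S-m$ and $\operatorname{curl}j_S=b_S$, where $j_S$ is divergence free up to a smooth gradient. Put
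$$U=U_S-m\log r,\qquad j=j_S/r .$$
On any ball, these are the Newtonian and Biot–Savart potentials, up to a smooth function and an $H^1$ gradient.

Apply (3.1) with $N=0$ and $n$ large, and write $V=U+c$. Since $-\Delta U=\mu$, we have $\int G_0(V)d\mu=\int G_0'(V)\nabla V\cdot\nabla U$. Hence
$$\int G_0'(U+c)\big(|j|^2-|\nabla U|^2+|\nabla c|^2\big)\ge0. \tag{4.1}$$

First take the cutoff near a point of the $i$-th ray, and add to $c$ a constant tending to $-\infty$. Per unit length of the ray, the three terms tend to $2\pi b_i^2/m_i$, $-2\pi m_i$ and $0$. Thus $m_i=|b_i|\ge1$.

Monotonicity gives $m_i\le m$. If equality holds, the cone is also conical about $p_i$. It is then invariant in that direction, so it is an $m$-line. We therefore assume that $m_i<m$ for all $i$ and seek a contradiction.

Put $\tau=U_S/m$, $\rho=e^\tau$ and $\hat\jmath=j_S/m$. Let $d$ be the distance to $\{p_i\}$. Near $p_i$ we have $\rho\approx d^{-m_i/m}$ and $|\hat\jmath|^2-|\nabla\tau|^2=O(1/d)$, so their product is integrable.

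Use in (4.1) a nonincreasing radial cutoff at radius $R\to\infty$. Since $G_0'(v)\le e^{3v/2m}$, the cutoff term is $O(R^{-1/2})$. The radial integral of $G_0'(U+c)$ is bounded by $C\rho$ and tends to a positive multiple of $\rho$. Therefore
$$\mathcal I:=\int_{S^2}\rho\,\big(|\hat\jmath|^2-|\nabla\tau|^2-1\big)\ge0. \tag{4.2}$$

Let $J$ be the quarter rotation with $\operatorname{curl}J\nabla=-\Delta$. Let $Y$ be a smooth function equal to $\operatorname{sign}b_i$ near each $p_i$. Denote the smooth parts of $\mu_S/m$ and $b_S/m$ by $\mu_0$ and $b_0$. Integration by parts gives
$$\mathcal I=\int\rho\Big|\hat\jmath-\frac{J\nabla(\rho Y)}\rho\Big|^2-\int\rho\big(\mu_0(1+Y^2)-2b_0Y\big)-\int\rho\big(|\nabla Y|^2-Y^2\big). \tag{4.3}$$
The leading boundary terms on small circles about $p_i$ cancel, and the remainder is $O(\rho d)\to0$. The second integral is nonnegative because $|b_0|\le\mu_0$.

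Fix one such function $Y_0$. Orthogonal projection in $L^2(\rho)$ gives
$$\hat\jmath-\rho^{-1}J\nabla(\rho Y_0)=-\nabla\phi+\rho^{-1}J\nabla n_1 .$$
Hardy's inequality gives $\int n_1^2/(\rho d^2)<\infty$. Hence $n_1/\rho$ can be approximated by smooth functions vanishing near the $p_i$, in the norm with square $\int\rho(|\nabla\cdot|^2+|\cdot|^2/d^2)$.

Put $Y=Y_0+n_1/\rho$, and choose the constant in $n_1$ so that $\int\rho Y=0$. Then $Y\ne0$, since $\int\rho Y_0^2/d^2=\infty$. Approximating $\phi$ and $Y$ in (4.2) and (4.3), we get
$$\int\rho|\nabla Y|^2\le\int\rho Y^2. \tag{4.4}$$

Solve $\Delta h=-\rho Y\in L^2$, and put $X=\nabla h/\rho$. For smooth weights, Bochner's formula on $S^2$ reads
$$\int\frac{(\operatorname{div}\rho X)^2+(\operatorname{curl}\rho X)^2}{\rho}=\int\rho\big((2-\Delta\tau)|X|^2+2|S^\circ X|^2\big),$$
where $S^\circ X$ is the trace-free symmetric part of $\nabla X$. Smooth $\tau$ by the heat flow, which preserves $\Delta\tau\le1$, and keep $h$ fixed. Fatou's lemma gives
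$$\int\rho\big(|X|^2+2|S^\circ X|^2\big)\le\int\rho Y^2=\int\rho\,X\cdot\nabla Y .$$
Together with (4.4), this forces $X=\nabla Y$ and $S^\circ X=0$.

Thus $Y$ is a nonzero multiple of $\beta+\cos\varphi$, for some constant $\beta$ and colatitude $\varphi$. Since $\rho\nabla Y$ is a gradient, $\tau$ depends only on $\varphi$. The equation $\operatorname{div}(\rho\nabla Y)=-\rho Y$ becomes
$$\tau'\sin\varphi=\beta-\cos\varphi .$$
The values of $m_i/m$ at the two poles are therefore $1-\beta$ and $1+\beta$. One of them is at least $1$, a contradiction. $\square$

## 5. The regularity scale and the neck

Fix $x_0\in\Sigma$, and let $m=\Theta(x_0)$. Throughout §§5–7, points are close to $x_0$ and radii are small before rescaling. Define
$$s_0(y)=\inf\{r:\theta(y,r)>m-1+\varepsilon_0\},\qquad D(x)=\inf_y\big(|x-y|+s_0(y)\big).$$
The function $D$ is $1$-Lipschitz, and it vanishes exactly where $\Theta=m$.

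**Lemma 6.** *Suppose $x_i\to x_0$, $r_i\to0$ and $D(x_i)/r_i\to0$. Along a subsequence, the rescalings converge to an $m$-line $\ell$ through $0$. The rescaled maps converge smoothly to a constant off $\ell$, and the rescaled $D$ converges locally uniformly to $\operatorname{dist}(\cdot,\ell)$.*

*Proof.* The limit satisfies $m-1+\varepsilon_0\le\theta(0,r)\le m$. Its density at $0$ is an integer, so $\theta(0,r)\equiv m$. Apply Proposition 5. The remaining assertions follow from $\varepsilon$-regularity and the definition of $D$. $\square$

Equivalently, for any tolerance, these conclusions hold approximately once $r/D(x)$ is large enough. Fix $A_1\ge1$ such that they hold within a small tolerance, depending only on $m$, whenever $r\ge A_1D(x)$. Put $A=4A_1$.

Call $x$ a *core point* if $D\ge D(x)/2$ on $B_{AD(x)}(x)$. This includes all zeros of $D$. By repeatedly halving $D$, we find for every $y$ a core point $x$ with
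$$|x-y|\le2AD(y),\qquad D(x)\le D(y). \tag{5.1}$$
In Lemma 6, the limits of core points are therefore exactly the points of $\ell$.

**Lemma 7.** *Let $0<\vartheta\le\frac14$. Suppose $x$ is a core point and all core points in $B_r(x)$ satisfy $D\le S$. Then at points of $B_{r/2}(x)$ with $D>C_\vartheta S$,*
$$D|\nabla u|\le C_\vartheta\big((D/r)^{1-\vartheta}+(S/D)^{1-\vartheta}\big).$$

*Proof.* Normalize $r=1$. Given $\sigma>0$, Lemma 6 and (5.1) provide $K$ such that $D|\nabla u|\le\sigma$ on $B_{3/4}(x)\cap\{D>KS\}$. The upper and lower density bounds give
$$|\{D\le\varrho\}\cap B_R|\lesssim\varrho^2R\qquad(\varrho\le R).$$

Let $\|f\|_{M^p}$ be the supremum over balls of $R\,(|B_R|^{-1}\int_{B_R}|f|^p)^{1/p}$. For $p<2$, the local $M^p$ norm of $\nabla u$ is $O(1)$, and that of $1_{\{D>KS\}}\nabla u$ is $O(\sigma)$.

Take $2/q=1-\vartheta$ and $q'<p<2$. We use the Fefferman–Phong inequality [CF] in its dual form
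$$\big\||x|^{-2}*(fv)\big\|_q\lesssim\|f\|_{M^p}\|v\|_q .$$
For every constant vector $c$, the harmonic map equation can be written as
$$-\Delta u=\sum_i\partial_i\big((u-c)\times(u\times\partial_iu)\big).$$

Let $o(R)$ be the mean $L^q$ oscillation of $u$ on $B_R(y)$, where $y\in B_{1/2}(x)$ and $KS\le R\le\frac14$. On this ball, $u$ differs from a harmonic function by at most $C\sigma\,o(R)+C(KS/R)^{2/q}$ in mean $L^q$ norm. Hence
$$o(\lambda R)\le(C\lambda+C_\lambda\sigma)\,o(R)+C_\lambda(KS/R)^{1-\vartheta}.$$
Choose $\lambda$ small and then $\sigma$ small. Iteration gives $o(R)\lesssim R^{1-\vartheta}+(S/R)^{1-\vartheta}$. The interior gradient estimate at scale $D(y)$ finishes the proof. $\square$

## 6. A Harnack inequality for the regularity scale

Consider rescalings as in Lemma 6 that converge to the $x_3$-axis, and numbers $\Lambda=\Lambda_i\to\infty$. We work in the rescaled variables and suppress the index $i$. At core points put
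$$l(x)=\Lambda^{-1}\log\big(1/D(x)\big),$$
allowing the value $+\infty$.

**Proposition 8.** *Suppose $l\ge k_0>0$ at all core points in $B_{10}$. For every $K\ge k_0$ there are a subsequence and a continuous function $p_K$ on $(-10,10)$ such that*
$$\min(l(x_i),K)\to p_K(t)\quad\text{whenever core points }x_i\to(0,0,t).$$
*Moreover, $\max_{[-2,2]}p_K\le C_0\min_{[-2,2]}p_K$ for an absolute constant $C_0$.*

The statement is trivial for $K=k_0$, and it is preserved when $K$ decreases. We assume it for $K$ and prove it for $K'=(1+\vartheta)K$, where $\vartheta>0$ is small and depends only on $m$. By a diagonal argument, it suffices to work over a compact subinterval of $(-10,10)$.

Choose a smooth function $p$ with $(1-2\vartheta)p_K\le p\le(1-\vartheta)p_K$. If $m=1$, put $q\equiv K'$. If $m\ge2$, choose a smooth $q$ such that
$$(1+\vartheta)p_K\le q\le\min\big(K',(1+4\vartheta)p_K\big),\qquad q=K'\ \text{ where }p_K\ge(1-\vartheta)K .$$
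Set
$$S=e^{-\Lambda p},\qquad R=S^{1/2},\qquad \delta=e^{-\Lambda q}.$$

We write $X\lessapprox Y$ if $X\le S^{-C\vartheta}Y$ for large $i$, with **$C$ independent of $\vartheta$**. In particular, powers of $\Lambda$ are $\lessapprox1$.

A *short interval* has a small length, independent of $i$. We choose this length so that $S$ varies on the interval by at most a factor $S^{-\vartheta}$, and each of its values bounds $D$ at all core points over the interval. By (5.1),
$$D\ge e^{-\Lambda(p_K+o(1))}\quad\text{at all points over }\{p_K\le(1-\vartheta/2)K\}. \tag{6.1}$$

### Step 1. A central curve

Fix a cutoff $\chi$ that equals $1$ on $[0,1]$ and vanishes beyond $2$, and a bump function $\varphi_0$ of integral one. Let $x$ be a core point and $S^{1-\vartheta}\le r\lesssim R$. Use cylindrical coordinates about the oriented line given by Lemma 6 at $(x,r)$. For a Killing field $X$, define the flux
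$$\mathcal W_{x,r}(X)=\int\chi(|z|/r)\,r^{-1}\varphi_0(t/r)\,T(e_t,X).$$

The field $TX$ is divergence free. So two such fluxes, with comparable radii and centers at distance $\lesssim r$, differ by an integral over the region $D\approx r$. By Lemma 7, the difference is
$$\lesssim r^2\sup_{D\approx r}|\nabla u|^2\,\sup_{B_{Cr}(x)}|X|\ \lessapprox\ (S/r)^2\sup_{B_{Cr}(x)}|X|. \tag{6.2}$$

Evaluating $\mathcal W_{x,R}$ on translations defines a force $\mathbf f_x=2\pi m\,e_t+o(1)$. Evaluating it on rotations about $x$ defines a torque $\mathbf t_x$. Summing (6.2) over dyadic radii gives $|\mathbf t_x|\lessapprox S$. The axis
$$\ell_x=x+\frac{\mathbf f_x\times\mathbf t_x}{|\mathbf f_x|^2}+\mathbb R\,\mathbf f_x$$
depends only on the functional $\mathcal W_{x,R}$, and it passes within $\lessapprox S$ of $x$. If $|x-x'|\lesssim R$, then (6.2) shows that $\ell_x$ and $\ell_{x'}$ are within $\lessapprox SR$ of each other on $B_{CR}(x)$.

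Patch these axes with a partition of unity at scale $R$. We get a smooth curve $\gamma$ with curvature $\kappa\lessapprox S^{1/2}$. Its unit tangent is within $\lessapprox S$ of $\mathbf f_x/|\mathbf f_x|$, and all core points lie within $\lessapprox S$ of it. By Lemma 6 it has no endpoints in the region considered, so it converges in $C^1$ to the $x_3$-axis. It has only one component, since two would contradict Lemma 6 at the scale of their distance.

From now on, $(z,t)\in\mathbb C\times\mathbb R$ are Fermi coordinates about $\gamma$, with a parallel normal frame. We regard $S,R,\delta$ as functions of $t$, which changes them only by factors $e^{o(\Lambda)}$. The metric is $|dz|^2+\mathcal L^2dt^2$, where $\mathcal L=1+O(\kappa|z|)$ is affine in $z$. Put $N=\partial_t/\mathcal L$ and $\chi_R=\chi(|z|/R)$.

By Lemma 7 and (5.1), there are a fixed small $\ell_0$ and a scale $S_1=S^{1-C_1\vartheta}$ such that, for $|z|\le\ell_0$,
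$$|\nabla u|\lessapprox1+S|z|^{-2}\quad(|z|\ge S_1),\qquad |\nabla u|\lesssim|z|^{-1/10}\quad(|z|\ge R/4). \tag{6.3}$$
We take $C_1$ large enough that the energy of a slice outside radius $S_1$ is $o(1)$. Comparing fluxes once more gives, as a bound on measures in $t$,
$$\Big|\int\chi_R\,T(N,\partial_{z_a})\,dz\Big|\lessapprox S\qquad(a=1,2). \tag{6.4}$$

In these coordinates, $\mathsf B$ is a divergence-free vector measure $(b,\beta)$ with $\beta=N\cdot\mathsf B/\mathcal L$. We rename $\mu/\mathcal L$ as $\mu$ and put $\varepsilon=\mu-\beta$. By (2.1) and (2.4),
$$|b|^2\le2\mathcal L^2\varepsilon\mu,\qquad \Big|\int\chi_R\,\beta\,dz-2\pi m\Big|\lessapprox S. \tag{6.5}$$

Regard $j$ as a one-form, write $J\nabla=(\partial_2,-\partial_1)$, and put
$$Z=(j_z-J\nabla V,\ j_t,\ V_t).$$
We have $\operatorname{curl}N=\nabla\log\mathcal L\times N$. Also $\int\nabla_zF_0(V)\cdot\nabla_z\mathcal L\,dz=0$, since $\mathcal L$ is affine. Completing the square in (3.1) therefore gives
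$$2\int(1-C\kappa)G_0(V)\,d\varepsilon\le\int\Big((1+C\kappa)G_0'(V)|Z|^2+C\kappa\,G_0(V)|Z_z|\Big)dz\,dt. \tag{6.6}$$

### Step 2. The test functions

We use three-dimensional potentials below a scale $h=h(t)$ and two-dimensional potentials above it. Both later choices of $h$ satisfy $S^2\le h\lessapprox S$, $|h'|\lesssim\Lambda h$ and $|h''|\lesssim\Lambda^2h$.

Let $\varphi$ be a radial mollifier supported in $B_1$, let $\Gamma=1/4\pi|x|$, and put $\Gamma_h=\Gamma-\Gamma*\varphi_h$. This kernel is nonnegative and supported in $B_h$. Using flat convolution in $(z,t)$, write
$$\nu^\sharp=\Gamma_{h(t)}*\nu,\qquad \bar\nu=\varphi_{h(t)}*\nu .$$
The field $(\tilde b,\tilde\beta)=\mathsf B-\operatorname{curl}\operatorname{curl}\mathsf B^\sharp$ is smooth and divergence free. It differs from $(\bar b,\bar\beta)$ by $O(h\Lambda^2)\,h^{-3}\mu(B_h(x))$.

Let $\tilde U(\cdot,t)$ be the potential of $\chi(2|z|/\ell_0)\tilde\beta$, plus a function $c(t)$. On $|z|<\ell_0/2$, complete $\tilde\jmath_z=J\nabla\tilde U$ to a one-form $\tilde\jmath$ with curl $(\tilde b,\tilde\beta)$. Then $f=\tilde U_t-i\tilde\jmath_t$ satisfies $2f_{\bar z}=\tilde b$. Write
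$$f=f_1+f_2,\qquad f_1=\mathcal C(\chi_R\tilde b).$$
Choose $c'$ and the free function of $t$ in $\tilde\jmath_t$ so that $f_2(0,t)=0$. By (6.3) and the convergence $\nabla u\to0$ off the axis, on $|z|\le\ell_0/4$ we have
$$|f_2|\lesssim|z|^{1/2},\qquad \tilde U=(\text{potential of }\chi_R\tilde\beta)+c_1(t)+o(1)|z|,\qquad c_1=o(1). \tag{6.7}$$

The pair
$$U=\mu^\sharp+\tilde U,\qquad j=\operatorname{curl}\mathsf B^\sharp+\tilde\jmath$$
is admissible.

Let $\mathsf M\mu$ be the maximal function at scales below $h$. We have $\mu^\sharp\le\int_0^h\theta(x,r)\frac{dr}r+C$ and $\theta(x,r)\le\min(m+o(1),Cr^2\mathsf M\mu)$. Hence $e^{\mu^\sharp/m}\lesssim(1+h^2\mathsf M\mu)^{1/2+o(1)}$. The weak maximal inequality shows that
$$e^{3\mu^\sharp/2m}\text{ has bounded mean on every ball of radius }h. \tag{6.8}$$

Let $Z^\sharp$ be the contribution of $\mu^\sharp$ and $\mathsf B^\sharp$ to $Z$. It consists of $\operatorname{curl}(\mathsf B-\mu e_t)^\sharp$ and $\operatorname{div}\mathsf B^\sharp-\operatorname{div}(\mathsf B-\mu e_t)^\sharp$. Since $\operatorname{div}\mathsf B=0$,
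$$|Z^\sharp|\lesssim I_h(\xi\mu),\qquad\text{where }\ \xi^2\mu\lesssim\varepsilon+h^2\Lambda^2\mu. \tag{6.9}$$

In Proposition 4 take $n=m$ and
$$\alpha=\big(a\,\eta(t)\,\chi(8|z|/\ell_0)-\delta(t)\big)_+ .$$
Integrate (6.6) against $a^{-3}da$ on $(0,\infty)$, and denote this integration by $\langle\cdot\rangle$. On $|z|\le\ell_0/8$ the measure becomes $\eta^2(\alpha+\delta)^{-3}d\alpha$. Thus $\langle G_0(V)\rangle=\eta^2G(U)$ there, where
$$G=F',\qquad F(v)=\int_0^\infty F_0(v+m\log\alpha)\,\frac{d\alpha}{(\alpha+\delta)^3}.$$
Both $F_0$ and $F$ are convolutions of log-concave functions, so they are log-concave.

Write $\varrho=e^{-v/m}$. Direct integration gives $G'\le2G$, $|G''|\le2G'$, and
$$G\approx\frac1{(\varrho+\delta)^2}\times\begin{cases}1,&m\ge2,\\ \log(2+\varrho/\delta),&m=1,\end{cases}\qquad G'\approx\frac{\varrho}{\varrho+\delta}\,G. \tag{6.10}$$
For $\varrho\lesssim1$ it also gives
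$$\Big\langle G_0'(v+m\log\alpha)\frac{|\nabla\alpha|^2}{\alpha^2}\Big\rangle\lesssim\frac{\Lambda^3(\eta^2+\eta'^2)}{\varrho(\varrho+\delta)}. \tag{6.11}$$

Put $\Lambda_m=\Lambda$ for $m\ge2$, and $\Lambda_m=\Lambda^2$ for $m=1$. In the region $|z|\ge\ell_0/8$ the functions $U,\nabla U,j$ are bounded. That region contributes $o(\Lambda_m)\int(\eta^2+\eta'^2)$ to the right side of (6.6).

We also need a crude estimate for $\mathcal C$. Suppose $|b'|^2\lesssim\mu'\varepsilon'$, with supports in the unit disc and $\mu'\lesssim h^{-2}$. Then for $S\le r\le1$,
$$\int\frac{|\mathcal Cb'|^2}{(|z|+r)^2}\lesssim\Lambda^2\Big(h+\int\mu'\Big)\int\frac{\varepsilon'}{(|z|+r)^2}. \tag{6.12}$$
To see this, apply Cauchy–Schwarz with weight $|y|+r$, and use
$$\int\frac{dz}{(|z|+r)^2|z-y||z-y'|}\lesssim\frac{\Lambda\log(3/|y-y'|)}{(|y|+r)(|y'|+r)} .$$

### Step 3. A rough bound for the excess

Put $w=(|z|+S)^{-2}$. We claim that over every short interval,
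$$\int_{|z|<\ell_0}w\,d\varepsilon\lessapprox1. \tag{6.13}$$

In this step only, use a fixed cutoff $\eta$ on a slightly larger interval. Take the constants $h=S^{1-C_2\vartheta}$ and $\delta=S^{1-2C_2\vartheta}$, with $S$ evaluated at the midpoint. Choose $C_2$ large compared with the constants in Step 1.

The flux within radius $2S_1$ is $2\pi m+o(1)$, so $D=o(h)$ on $\gamma$. Lemma 6 gives
$$E(t):=h^{-1}\varepsilon\big(B_{10h}(0,t)\big)=o(1).$$
By (6.3) and (6.5), $e^{-U/m}\approx(|z|+h)e^{-\mu^\sharp/m}$. With $w_1=G(m\log\frac1{|z|})$, we obtain
$$G(U)\approx w_1,\qquad G'(U)\lesssim w_1\,e^{-\mu^\sharp/m}\,\frac{|z|+h}{|z|+\delta}.$$

Let $\mathcal X=\int\eta^2w_1\,d\varepsilon$. We show that each term on the right of (6.6) is at most $o(1)\mathcal X+S^{-C\vartheta}$. Moving $\eta^2$ across a convolution costs only $O(h^2)\int w_1d\varepsilon=O(1)$.

*Cutoff terms.* These and the $f_2$ term are $\lessapprox1$, by (6.7), (6.8) and (6.11).

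*The terms with $Z^\sharp$.* Apply Lemma 2 locally, using (6.9). For $|z|\le\sqrt{h\delta}$, the factor $(|z|+h)/(|z|+\delta)$ is $o(1)$. Elsewhere $P_{4h}\mu=o(1)$. This bounds the quadratic term. The linear term is $\lesssim\kappa h\int\eta^2w_1\xi\,d\mu+O(1)$, and Cauchy–Schwarz applies.

*The term with $f_1$.* Split $\chi_R\tilde b=b_{\rm in}+b_{\rm out}$, with $b_{\rm in}=\chi(|z|/3h)\tilde b$. On the outer part of a slice, (6.3) gives $\int\bar\mu\lessapprox(S/h)^2$ and $\int|z|^2\bar\mu\lessapprox S^2$, with exponents independent of $C_2$. So (6.12) gives the required bound for $\mathcal Cb_{\rm out}$.

By (6.4) and (2.1),
$$\Big|\int b_{\rm in}\Big|\lesssim E+\int_{\rm out}\sqrt{\bar\varepsilon\bar\mu}+S^{1-C\vartheta}.$$
Since $E=o(1)$ and $|z|^{-2}\lesssim(\delta/h)^2w_1$ on the outer part, it follows that
$$\delta^{-2}\Big|\int b_{\rm in}\Big|^2\le o(1)\Big(\delta^{-2}E+\int w_1\bar\varepsilon\Big)+1 .$$
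Finally,
$$|\mathcal Cb_{\rm in}|\lesssim\frac{|\int b_{\rm in}|}{|z|+h}+\frac{hE^{1/2}}{(|z|+h)^2},$$
and therefore
$$\int G'(U)|\mathcal Cb_{\rm in}|^2dz\lesssim\delta^{-2}\Big(\Big|\int b_{\rm in}\Big|^2+\frac h\delta E\Big).$$

Absorbing $o(1)\mathcal X$ gives $\mathcal X\lessapprox1$. Since $w\lessapprox w_1$, this proves (6.13).

### Step 4. Cancellation of the main terms

Return to $\delta=e^{-\Lambda q}$, and take $h=S^{11/10}$ and $h_1=S^{21/20}$. Put
$$\mathcal E(t)=1+h^{-1}\int_{|t'-t|<Ch}w\,d\varepsilon ,$$
where $C$ may be enlarged finitely many times. By (6.13), $\int\mathcal E\,dt\lessapprox1$ on short intervals, and $\mathcal E\lessapprox1/h$.

In this step, $c>0$ denotes constants depending only on $m$. If $\vartheta$ is small enough, a quantity $\lessapprox S^c\mathcal E$ has integral $o(1)$ in $t$. We call such quantities *negligible*. We allow any $\eta\in C^1_c$ with
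$$0\le\eta\lesssim1,\qquad \eta'^2\lessapprox\mathcal E. \tag{6.14}$$

**Estimates on slices.** Split a slice at $|z|=S^{3/4}$, using $\mathcal E\lessapprox1/h$ inside and (6.3) outside. This gives the first bound below. The others follow from (6.5), Cauchy–Schwarz and (6.12):
$$\int\chi_R\bar\varepsilon\lesssim S^{1/3},\qquad \int\chi_R|\tilde b|\lessapprox S\mathcal E^{1/2}\lessapprox S^{9/20},\qquad \int w|f_1|^2\lessapprox\mathcal E. \tag{6.15}$$
Moreover $|f_1|\lessapprox S\mathcal E^{1/2}/h$ everywhere, and $|f_1|\lessapprox S\mathcal E^{1/2}/|z|$ for $|z|\ge4R$.

Let $\omega(\cdot,t)$ be the multiple of $\chi_R\bar\mu$ with mass exactly $2\pi m$. Let $W$ be its potential plus $c_1(t)$. The normalizing factor is $1+O(S^{1/3})$, and
$$\tilde U=W+O(S^{1/4})+o(1)|z|. \tag{6.16}$$

By (6.15) and $\partial_t\tilde\beta=-\operatorname{div}\tilde b$, the slices move with speed $o(1)$. This gives:

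> **(P)** At any scale $r\in[h_1,S^{3/4}]$, about a point $(z,t)$ with $|z|\lesssim S^{3/4}$, the rescalings of $\mu$ and of $\omega(\cdot,t)\,dz\,dt'$ have the same weak limits. The rescaled excess tends to zero.

Let $2\pi\,n(z,r)$ be the $\omega$-mass of the disc of radius $r$ about $z$. Then $n\le m$ and $W=\int_0^1n(z,r)\frac{dr}r+c_1$. By the maximal inequality, for each $\varrho$ we have $n(z,r)\le r^2/\varrho^2$ for all $r$, outside a set of area $O(\varrho^2)$. Hence
$$|\{z:e^{-W/m}<\varrho\}|\lesssim\varrho^2. \tag{6.17}$$

**Good and bad points.** Call $x$ *good* if $\theta(x,h_1)\le\varepsilon_0$. Then $|\nabla u|\lesssim1/h_1$ nearby. On $B_{Ch}(x)$ it follows that $\mu^\sharp+P_{4h}\mu\lesssim S^c$ and $\operatorname{osc}\tilde U\lesssim S^c$.

If $x=(z,t)$ is bad, then $|z|\le2S_1$. By monotonicity and (P), $n(z,r)\gtrsim\varepsilon_0$ for $2h_1\le r\le S$. Also $n(z,r)\ge m-o(1)$ for $r\ge4S_1$. For small $\vartheta$, this gives
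$$e^{-W/m}\le S^{1+c}\quad\text{on }B_{Ch}(x).$$

At a bad point we also have $\delta\ge S^{1+C\vartheta}$. For $m\ge2$ this holds by construction. For $m=1$, (6.1) shows that there are no bad points where $p_K\le(1-\vartheta)K$. So (6.10) gives, on $B_{Ch}(x)$,
$$G(U),\ G(W)=G(\infty)\big(1+O(S^c)\big),\qquad G'(W)+e^{\mu^\sharp/m}G'(U)\lesssim S^cw .$$
At all points, $G(U)+G(W)\lessapprox w$. For $m=1$ this again uses (6.1) and $\varepsilon$-regularity.

**Reduction of the inequality.** We simplify (6.6) in three stages.

(i) By Lemma 2, (6.9) and the two cases just described, $G'(U)|Z^\sharp|^2$ has integral $\lessapprox S^c$ over each short interval. The terms with $|f|^2$ and $(\alpha_t/\alpha)^2$ have integrals $\lessapprox1$, by (6.15), (6.11), (6.8) and (6.17). So all terms containing $Z^\sharp$ or $\kappa$ contribute $o(1)$.

(ii) In the remaining terms on the right, we may replace $U$ by $\tilde U$. At good points the relative error is $O(S^c)$. At bad points the $|f|^2$ term is negligible, because $G'\lesssim S^cw$. The $(\alpha_t/\alpha)^2$ term there is also negligible, by (6.8), (6.11), (6.14) and
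$$\delta^{-1}\int_{\{e^{-W/m}\le S^{1+c}\}}e^{W/m}\,dz\lessapprox S^c .$$
The mixed term is handled by Cauchy–Schwarz.

(iii) By (6.7), (6.15) and (6.16), up to a negligible quantity,
$$\int G'(\tilde U)|f|^2dz=\int G'(W)|\mathcal C(\chi_R\bar b)|^2dz+o(\Lambda_m).$$
Here (6.12) bounds the contribution of $\tilde b-\bar b$ by $\lessapprox(h/S)^2$.

Now $|\chi_R\bar b|^2\le2(1+O(S^c))\,\omega\,\chi_R\bar\varepsilon$. Since $\omega$ has mass exactly $2\pi m$, (6.10) verifies the growth hypothesis of Lemma 3. Therefore
$$\int G'(W)|\mathcal C(\chi_R\bar b)|^2dz\le2\big(1+O(S^c)\big)\int G(W)\chi_R\bar\varepsilon\,dz .$$

For $|x-y|\le h$ in the support of $\chi_R$, the values $G(W(x))$ and $G(U(y))$ agree up to relative error $O(S^c)$. This holds at both good and bad points. Also $h|\eta'|\lessapprox h^{1/2}$. After multiplication by $\eta^2$ and integration in $t$, the last expression is thus at most $2\int\eta^2G(U)\,d\varepsilon+o(1)$.

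This cancels against the left side of (6.6), and only the terms containing $\alpha_t$ remain. Define
$$M(t,\alpha)=\int_{|z|<\ell_0/8}G_0(\tilde U+m\log\alpha)\,dz .$$
We have proved
$$\int\Big\langle\frac{2\alpha_t}\alpha\,\partial_tM+\frac{\alpha_t^2}\alpha\,\partial_\alpha M\Big\rangle dt\ge-o(\Lambda_m)\int(\eta^2+\eta'^2)-o(1).$$

Set
$$H(t)=\int_0^\infty\frac{M\,d\alpha}{\alpha(\alpha+\delta)^2},\qquad \mathcal R(t)=\delta\int_0^\infty\frac{M\,d\alpha}{\alpha^2(\alpha+\delta)^2}.$$
Substitute $\alpha_t=(\alpha+\delta)\eta'/\eta-\delta'$. Integrate the $\partial_\alpha M$ terms by parts in $\alpha$, and the $\delta'\partial_tM$ term by parts in $t$. Since $|\delta'|\lesssim\Lambda\delta$ and $|\delta''|\lesssim\Lambda^2\delta$, we get
$$\int(\eta\eta'H'+\eta'^2H)\ge-\int(\eta^2+\eta'^2)\Big(o(\Lambda_m)+C\mathcal R+C\Lambda^2\mathcal R\,1_{\operatorname{spt}\delta'}\Big)-o(1). \tag{6.18}$$

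### Step 5. The function $H$ measures the regularity scale

By (6.17), $M\lesssim\alpha^2$ for $m\ge2$, and $M\lesssim\alpha^2\log(2+1/\alpha)$ for $m=1$. Also $M\lesssim1$. Hence $\mathcal R=o(\Lambda_m)$ and $H\lesssim\Lambda_m$. The region $|z|\ge4R$ gives $H\gtrsim\Lambda_m$.

Say that a slice is *spread at scale $s$* if $n(z,s)\le m-\frac12$ for all $z$. In that case the proof of (6.17) shows, for $\varrho<s$, that outside a set of area $O(\varrho^2)$,
$$W\le m\log(1/s)+(m-\tfrac12)\log(s/\varrho)+C. \tag{6.19}$$
For $m\ge2$, this gives $M\lesssim\alpha^2(\alpha/s)^{1/m}$ when $\alpha\le s$.

By (P), the inequality $n(z,s)>m-\frac12$ implies $D(z,t)\lesssim s$. So by (6.1), slices over $\operatorname{spt}\delta'$ are spread at scale $\delta e^{\vartheta k_0\Lambda/2}$. On these slices $\mathcal R$ is exponentially small in $\Lambda$. Thus the whole bracket in (6.18) is $o(\Lambda_m)$.

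Now let $x=(z_x,t)$ be a core point, and put $s=\max(D(x),\delta(t))$. Then
$$\Lambda^{-1}\log(1/s)=\min(l(x),K')+o(1).$$
Let $\tau(r)$ be the $\omega$-mass outside the disc of radius $r$ about $z_x$.

For $A_1s\le r\le S^{3/4}$, the line given by Lemma 6 at $(x,r)$ is nearly vertical, by (P). So $r|\nabla u|$ is small near the circle $|z-z_x|=r$, and $n(z_x,r)\ge m-\frac14$. The flux through an annulus between two such circles is the difference of the areas $\mathcal A$ in (2.4). Averaging over the mollifier and using (6.15), we obtain
$$\tau(r)\lesssim-r\tau'(r)+S^{1/4}.$$
Hence $\tau(r)\lesssim(s/r)^c+S^{1/4}$. Also $\omega\lesssim|z-z_x|^{-2}$ outside radius $A_1s$. Together these give
$$\tilde U=m\log\frac1{|z-z_x|}+o(1)\qquad\text{for }|z-z_x|\ge\Lambda s. \tag{6.20}$$

If $s>\delta$, the slice is spread at scale $s/C$ for a large constant $C$. Indeed, a disc violating this must meet the disc of radius $A_1s$ about $z_x$. Its center would have $D<D(x)/2$, contrary to the definition of a core point.

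By (6.17) and (6.19), the region $|z-z_x|<\Lambda s$ therefore contributes $O(\log\Lambda)$ to $H$ if $m\ge2$, and $O(\Lambda\log\Lambda)$ if $m=1$.

On the remaining region, use (6.20) and integrate in $\alpha$ first. With $r=|z-z_x|$, the integrand is asymptotic to a positive constant times $r^{-2}$ if $m\ge2$. It is asymptotic to $\frac12r^{-2}\log(r/\delta)$ if $m=1$. Consequently
$$\frac{H(t)}{\Lambda_m}=\Phi\big(\min(l(x),K')\big)+o(1),\qquad \Phi(l)=\begin{cases}c_m\,l,&m\ge2,\\ \frac\pi2\,l\,(2K'-l),&m=1,\end{cases} \tag{6.21}$$
where $c_m>0$.

### Step 6. Conclusion

Fix a smooth cutoff $\zeta(t)\ge0$, and take $\eta=\zeta\,(H/\Lambda_m)^{-1/2}$. Since $|H'|\lessapprox1+\int w|f|\lessapprox\mathcal E^{1/2}$, this choice satisfies (6.14). We compute
$$\eta\eta'H'+\eta'^2H=\Lambda_m\Big(\zeta'^2-\tfrac14\zeta^2\,|(\log H)'|^2\Big).$$
After absorbing the error term, (6.18) becomes
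$$\int\zeta^2\,|(\log H)'|^2\le4\int\zeta'^2+o(1).$$

So a subsequence of $\log(H/\Lambda_m)$ converges locally uniformly. The oscillation of its limit on $[-2,2]$ is bounded by an absolute constant. The function $\Phi$ is strictly increasing on $[0,K']$, and $\Phi(l)/l$ varies by at most a factor two. Hence (6.21) gives the statement for $K'$. This proves Proposition 8. $\square$

## 7. Singular segments cannot end

**Proposition 9.** *Every $x_0\in\Sigma$ is an interior point of a straight segment contained in $\Sigma$.*

*Proof.* Write $l(x,r)=\log(r/D(x))$. Put $C_*=2C_0$ and $k_0=\frac14(2C_*)^{-30}$. By contradiction, Proposition 8 provides $\Lambda_*\ge100$ with the following property, near $x_0$ and for small $r$.

> **(H)** Let $x$ be a core point with $\Lambda=l(x,r)\in[\Lambda_*,\infty)$. If $l(\cdot,r)\ge k_0\Lambda$ at all core points in $B_{10r}(x)$, then $l(\cdot,r)\le C_*\Lambda$ at all core points in $\overline B_r(x)$.

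Fix $\Lambda^*\gg\Lambda_*$. We first prove the following for sufficiently small $r$.

> **(H′)** If $y$ is a core point with $l(y,r)\ge2C_*\Lambda^*$, then $l(\cdot,r)\ge\Lambda^*$ at all core points in $\overline B_r(y)$.

Let $r_n=100^nr$, and let $\lambda_n$ be the infimum of $l(\cdot,r_n)$ over core points in $\overline B_{r_n}(y)$. By Lemma 6 and the choice of $\Lambda^*$, we have $\lambda_n\ge\Lambda_*$ as long as $r_n$ is small.

Suppose $\lambda_n<\Lambda^*$. Take a core point $x$ in this ball with $l(x,r_n)\le\lambda_n+1$. The conclusion of (H) fails at $y$, so its hypothesis fails. Therefore
$$\lambda_{n+1}\le k_0(\lambda_n+1)+\log100\le\lambda_n/2 .$$
If $\lambda_0<\Lambda^*$, this gives a contradiction within $\log_2\Lambda^*$ steps. So (H′) holds.

Next we show that all core points close enough to $x_0$ have $D=0$. Call $(x,y,r)$ a *jump* if $x,y$ are core points with $|x-y|\le r$, $D(x)>0$, and
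$$l(y,r)\ge2C_*\max\big(l(x,r),\Lambda^*\big).$$
For a jump, (H′) gives $\Lambda:=l(x,r)\ge\Lambda^*$. By (H), there is a core point $x'\in B_{10r}(x)$ with $l(x',r)<k_0\Lambda$. By (H′) at radius $11r$, we have $l(x',r)\ge\Lambda^*-3$. Hence $\Lambda^*\le2k_0\Lambda$.

Lemma 6 provides core points $x'=y_0,\dots,y_{30}=x$ with consecutive distances at most $r/2$. The numbers $a_i=\max(l(y_i,r/2),\Lambda^*)$ satisfy $a_0\le2k_0\Lambda$ and $a_{30}\ge\Lambda-1$. By the choice of $k_0$, there is a first $i$ with $a_{i+1}\ge2C_*a_i$, and for this $i$ we have $a_i\le\Lambda/2$.

So $(y_i,y_{i+1},r/2)$ is a new jump. It lies within $11r$ of $x$, its radius is halved, and its value of $\Lambda$ is at most half the old one. Iteration stays near $x_0$ and eventually contradicts $\Lambda\ge\Lambda^*$. Thus there are no small jumps near $x_0$. A core point $x$ with $D(x)>0$ would give the jump $(x,x_0,|x-x_0|)$. This proves the claim.

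Lemma 7 now applies with $S\to0$ and $\vartheta=\frac14$, and gives $|\nabla u|\lesssim D^{-1/4}$. By the first bound in (6.2), the limit $\mathcal W_x=\lim_{r\to0}\mathcal W_{x,r}$ exists at every nearby zero of $D$, and
$$|\mathcal W_x-\mathcal W_{x'}|\lesssim|x-x'|^{3/2}.$$

By Lemma 6, for any two nearby zeros there is a third within $0.6|x-x'|$ of both. Since $2(0.6)^{3/2}<1$, repeated subdivision shows that $\mathcal W_x$ is independent of $x$. Its force is nonzero, and its torque about each zero of $D$ vanishes. Therefore these zeros lie on one straight line.

They form a closed subset of this line. An endpoint of a gap would contradict Lemma 6 and (5.1). So they fill a neighborhood of $x_0$ in the line. $\square$

## 8. The boundary

**Proposition 10.** *Near $\partial\Omega$, we have $L=0$, and $u$ is smooth up to the boundary.*

*Proof.* Fix $x_0\in\partial\Omega$. Let $d$ be the distance to $\partial\Omega$, and put $\mathbf n=\nabla d$.

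**First variation.** Near $x_0$, write $u_k=\mathcal Rv_k$, where $\mathcal R$ is a smooth $SO(3)$-valued function and $v_k$ is constant on $\partial\Omega$. Extend $v_k$ by this constant. Deform it by the flow of a field $X$ supported near $x_0$ with $X\cdot\mathbf n\ge0$ on $\partial\Omega$. This gives Lipschitz competitors, which can be smoothed. Since $e(u_k)-e(v_k)$ is affine in $\nabla v_k$ and the defect measure is singular, we obtain
$$\int T:\nabla X\ge-C\int_\Omega(1+|\nabla u|)(|X|+|\nabla X|)\,dx. \tag{8.1}$$

By convexity, radial contractions toward any $x\in\overline\Omega$ are allowed. They show that $e^{Cr}\theta(x,r)+Cr$ is nondecreasing, with a remainder as in (2.3).

Suppose $\Theta(x_0)=0$. Then $L=0$ nearby. Interior $\varepsilon$-regularity and the Poincaré inequality show that $u$ takes values in a small ball near $x_0$. Weakly harmonic maps with small image and smooth boundary data are smooth up to the boundary, with estimates [HKW, GH]. The same argument gives $\varepsilon$-regularity at the boundary. It remains to exclude $\Theta(x_0)>0$.

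**Tangent cones.** Suppose $\Theta(x_0)>0$. A tangent measure $\mu_\infty$ is a cone in a closed half-space with $Qx=0$, and (8.1) holds for it without error. Testing with $\varphi(|x|)\mathbf n$, where $\varphi$ is decreasing, shows that it is supported in the boundary plane.

By $\varepsilon$-regularity, its support $\mathcal N$ is a finite, nonempty union of rays. Tangential variations show that the tangential part of its stress is $\mathbf e\otimes\mathbf e\,\mu_\infty$, where $\mathbf e$ is the direction of the ray.

It follows that
$$K(r):=r+r^{-2}\int_{B_r(x_0)}d\,d\mu\ \longrightarrow\ 0\qquad(r\to0).$$
Call a dyadic radius $r$ a *record* if $r^{-3/2}K(r)$ is at least its value at all larger dyadic radii up to a fixed $r_0$. There are arbitrarily small records, because $K(r)\ge r$. We show that all small records satisfy
$$K(r/2)\ge\tfrac32K(r). \tag{8.2}$$
Then $r/2$ is again a record, and iteration contradicts $K\to0$.

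Rescale along any sequence of records $r_i\to0$, and put $K_i=K(r_i)$. Along a subsequence,
$$d\cdot\mu_i/K_i\to\nu,\qquad d\cdot T_i/K_i\to\mathsf T,\qquad r_i/K_i\to c_* .$$
The record property gives $\nu(B_R)\lesssim R^{7/2}$ for $R\ge1$.

**No energy remains off $\mathcal N$.** Put $w_i=(u_i-g(x_0))/K_i^{1/2}$. Off $\mathcal N$ we have $|\Delta w_i|\le o(1)|\nabla w_i|$, and the boundary values tend to zero smoothly.

The bound on $\int d\,|\nabla w_i|^2$ controls $\nabla w_i$ in $L^p$ for $p<1$. Local elliptic gradient estimates, which hold with any positive exponent, give $C^1$ convergence off $\mathcal N$ to a harmonic function $w$ with zero boundary values.

Reflect $w$ oddly, and let $\varrho=\operatorname{dist}(\cdot,\mathcal N)$. The same estimates on balls of radius comparable to $\varrho$ show that $\varrho|\nabla w|^2+\varrho^{-1}|w|^2$ is locally integrable. Odd test functions are $O(\varrho)$, so a cutoff argument shows that $w$ is harmonic across $\mathcal N$.

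Now $\int_{B_R}|d|\,|\nabla w|^2\lesssim R^{7/2}=o(R^4)$, which forces $w=0$. Hence $\mu_i/K_i\to0$ locally off $\mathcal N$.

**Concavity along the rays.** Test (8.1) with
$$X=\psi\,\mathbf n-d\,\nabla\psi+d^2\varphi\,\mathbf n,$$
cut off at $d\approx1$. Here $\psi\ge0$ and $\varphi$ are constant along normals. The rescaled error is $O(r_i)\int(r_i+|\nabla u_i|)=o(r_i)$. Divide by $K_i$ and pass to the limit. Uniform convexity gives a constant $c>0$ such that
$$\int\mathsf T:\nabla^2\psi-2\int\varphi\,\mathsf T_{\mathbf{nn}}\le-c\,c_*\int\psi\,d\mu_\infty .$$

Since $\varphi$ is arbitrary, $\mathsf T_{\mathbf{nn}}=0$. Near an open ray, use planar coordinates $(t,y)$ and take $\psi=(\sigma\pm y^2)\psi_0(t)$ near the ray. Letting $\sigma\downarrow0$ gives $\mathsf T_{yy}=0$. Since $\operatorname{tr}T=\mu$, it follows that $\mathsf T_{tt}=\nu$ there.

Thus, for radial $\psi\ge0$ that is constant near the origin,
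$$\int\psi''(|x|)\,d\nu\le-c\,c_*\int\psi\,d\mu_\infty .$$
The radial density of $\nu$ is therefore a nonnegative concave function on $(0,\infty)$. Such a function is nondecreasing and cannot be uniformly concave, so $c_*=0$. Taking $\psi$ nonincreasing then shows that the density is constant.

Allowing for an atom at the origin, we obtain $\nu(B_{1/2})\ge\frac12\nu(B_1)=\frac12$. Hence $K(r_i/2)\ge(2-o(1))K(r_i)$. This proves (8.2) and the proposition. $\square$

**Proof of Theorem 1.** By Proposition 10, $\Sigma$ is a compact subset of $\Omega$. If it were nonempty, a point of $\Sigma$ farthest from the origin would contradict Proposition 9. So $\Sigma=\emptyset$, $L=0$, and $u\in C^\infty(\overline\Omega;S^2)$.

By (2.2), the energies of $u_k$ converge to that of $u$. The convergence is therefore strong, and $u$ attains the infimum. Finally, every minimizer of $\mathcal F$ is the weak limit of a smooth minimizing sequence [BBC], so it is smooth. $\square$

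## References

[BB] F. Bethuel, H. Brezis, *Regularity of minimizers of relaxed problems for harmonic maps*, J. Funct. Anal. 101 (1991).

[BBC] F. Bethuel, H. Brezis, J.-M. Coron, *Relaxed energies for harmonic maps*, in Variational Methods (Paris, 1988), Birkhäuser, 1990.

[Be] B. Berndtsson, *Subharmonicity properties of the Bergman kernel and some other functions associated to pseudoconvex domains*, Ann. Inst. Fourier 56 (2006).

[Br] H. Brezis, *The interplay between analysis and topology in some nonlinear PDE problems*, Bull. Amer. Math. Soc. 40 (2003).

[CF] F. Chiarenza, M. Frasca, *A remark on a paper by C. Fefferman*, Proc. Amer. Math. Soc. 108 (1990).

[CN] J. Cheeger, A. Naber, *Quantitative stratification and the regularity of harmonic maps and minimal currents*, Comm. Pure Appl. Math. 66 (2013).

[DWW] Z. Dai, H. Wang, W. Wang, *Finiteness of singularities for higher-weight axially symmetric minimizers of the relaxed Dirichlet energy*, arXiv:2611.07414.

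[E] L. C. Evans, *Partial regularity for stationary harmonic maps into spheres*, Arch. Rational Mech. Anal. 116 (1991).

[GH] M. Giaquinta, S. Hildebrandt, *A priori estimates for harmonic mappings*, J. Reine Angew. Math. 336 (1982).

[GMS] M. Giaquinta, G. Modica, J. Souček, *The Dirichlet energy of mappings with values into the sphere*, Manuscripta Math. 65 (1989).

[HKW] S. Hildebrandt, H. Kaul, K.-O. Widman, *An existence theorem for harmonic mappings of Riemannian manifolds*, Acta Math. 138 (1977).

[HL1] R. Hardt, F.-H. Lin, *A remark on $H^1$ mappings*, Manuscripta Math. 56 (1986).

[HL2] R. Hardt, F.-H. Lin, *Mappings minimizing the $L^p$ norm of the gradient*, Comm. Pure Appl. Math. 40 (1987).

[HLP] R. Hardt, F.-H. Lin, C.-C. Poon, *Axially symmetric harmonic maps minimizing a relaxed energy*, Comm. Pure Appl. Math. 45 (1992).

[Hö] L. Hörmander, *$L^2$ estimates and existence theorems for the $\bar\partial$ operator*, Acta Math. 113 (1965).

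[JLY] W. Jiang, C. Li, W. Yu, *Prescribed singular sets for stationary harmonic maps*, arXiv:2609.21443.

[L] F.-H. Lin, *Mapping problems, fundamental groups and defect measures*, Acta Math. Sin. 15 (1999).

[M] L. Martinazzi, *A note on $n$-axially symmetric harmonic maps from $B^3$ to $S^2$ minimizing the relaxed energy*, arXiv:1011.5440.

[Mc] C. Marchal, *How the method of minimization of action avoids singularities*, Celestial Mech. Dynam. Astronom. 83 (2002).

[NV1] A. Naber, D. Valtorta, *Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps*, Ann. of Math. 185 (2017).

[NV2] A. Naber, D. Valtorta, *Energy identity for stationary harmonic maps*, arXiv:2401.02242.

[R] T. Rivière, *Gauge symmetry breaking in the asymptotic analysis of self dual Yang–Mills–Higgs $SU(2)$ monopoles*, arXiv:2604.06026.

[RS] T. Rivière, M. Struwe, *Partial regularity for harmonic maps and related problems*, Comm. Pure Appl. Math. 61 (2008).

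[SU] J. Sacks, K. Uhlenbeck, *The existence of minimal immersions of 2-spheres*, Ann. of Math. 113 (1981).
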